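\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{exa}[lem]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[lem]{Remark}

\renewcommand{\setminus}{\smallsetminus}
\newcommand{\Pp}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\xx}{\mathcal X}
\newcommand{\DD}{\mathcal D}
\newcommand{\KK}{\mathcal K}
\newcommand{\VV}{\mathcal V}
\newcommand{\OO}{\mathcal O}
\newcommand{\dd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Spec}{\operatorname{Spec}}
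\newcommand{\Proj}{\operatorname{Proj}}

\begin{document}
\title{Holomorphic membranes and Calabi--Yau mirrors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $\Q$-Gorenstein toric degeneration of a Fano manifold produces a monotone Lagrangian torus. We prove that the Floer potential of this torus compactifies to a proper family of Calabi--Yau varieties whenever the manifold has an anticanonical divisor with canonical singularities. There is no restriction on the dimension or on the singularities of the toric variety. The result extends to complete intersections, and carries the construction of Batyrev and Borisov beyond reflexive polytopes.
\end{abstract}

\maketitle

\section{Introduction}
The level sets of a Laurent polynomial in $n$ variables form a pencil of affine hypersurfaces. If the Newton polytope is reflexive, they close up to anticanonical divisors in a Gorenstein toric variety. This is the source of the mirror Calabi--Yau varieties of Batyrev and Borisov \cite{Ba,BB}. For an arbitrary polytope nothing of this kind holds: the level sets of a general polynomial carry one holomorphic $(n-1)$-form for each interior lattice point.

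Mirror symmetry predicts many exceptions. The mirror of a Fano manifold $X$ should be a variety with a proper function whose fibers are Calabi--Yau. Przyjalkowski \cite{Pr1} called a Laurent polynomial a {\em toric Landau--Ginzburg model} of $X$ if it meets three conditions. Its Newton polytope is the fan polytope of a toric degeneration of $X$. The constant terms of its powers give the regularized quantum period of $X$. Finally, it has a fiberwise compactification with trivial canonical class. He proposed that the toric degenerations of $X$ correspond to such polynomials. The polytopes in question need not be reflexive. Among the infinitely many degenerations $\Pp(a^2,b^2,c^2)$ of the plane \cite{HP}, only the plane itself is Gorenstein.

There is a natural candidate for the polynomial. A $\Q$-Gorenstein toric degeneration produces a monotone Lagrangian torus in $X$, and its disks of Maslov index 2 are counted by the Floer potential $W$. Galkin and Mikhalkin \cite{GM} proved the first condition for $W$. Tonkonog \cite{To} proved the second one, and conjectured that the potentials of monotone tori are the restrictions of the proper mirror to its torus charts. The third condition has been verified in families of examples, starting from a formula for the polynomial. These include Fano threefolds \cite{Pr2}, complete intersections in projective spaces \cite{Pr3} and many fourfolds \cite{Ov}.

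The main theorem of this paper, Theorem \ref{thm-main}, establishes the third condition. {\em If the smooth fibers of the degeneration have anticanonical divisors with canonical singularities, then $W:(\C^\times)^n\to\C$ extends to a projective morphism $Y\to\C$, where $Y$ has canonical singularities and trivial canonical class. In particular, a general level set of $W$ is an open subset of a Calabi--Yau variety.} The hypothesis concerns only the Fano manifold and not the toric variety. It holds if $|-K_X|$ has no base points, and for all Fano manifolds of dimension at most four \cite{Sh,Ka}. Throughout the paper, a Calabi--Yau variety is a normal projective variety with canonical singularities and trivial canonical class. The definition in \cite{Pr1} asks for a smooth compactification. We obtain one with terminal singularities, which is also what Batyrev's construction gives in higher dimensions.

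The theorem holds for complete intersections as well. If the anticanonical divisor splits into $k<n$ suitably transverse components, then $W$ splits as $W_1+\dots+W_k$, and the common level sets of the summands compactify to Calabi--Yau varieties of dimension $n-k$. Thus the mirror construction proposed in \cite{BCKS} for small toric degenerations produces Calabi--Yau varieties for arbitrary ones. Furthermore, $Y$ depends only on the family of smooth fibers with their anticanonical divisors. Different toric limits of this family give different torus charts of one variety.

We obtain $Y$ as the Proj of a ring of theta functions attached to the total space of the degeneration. Rings of this kind were constructed in \cite{GHK,GS,KWY}, and Budur \cite{Bu} has recently defined mirrors by means of loop spaces. Johnston \cite{Jo} related the Gross--Siebert ring to quantum periods. Carl, Pumperla and Siebert \cite{CPS} showed, in the setting of degenerations to unions of toric varieties, that properness of the potential reflects local irreducibility of the anticanonical divisor. Deducing the Calabi--Yau property from a degeneration to a Stanley--Reisner ring is also a known idea, see e.g. \cite{GHK,ArB,Bu}. Our task is to embed such a ring birationally into a ring of Laurent polynomials so that one of the theta functions becomes the Floer potential. For this purpose we construct the ring directly, by letting the marked points of holomorphic disks collide. This imitates the fusion product of Mirkovi\'c--Vilonen cycles, see \cite{BKK}, and uses Drinfeld's finite-dimensional models of arc spaces \cite{Dr}.

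In Section 2 we fix the setting and describe the dual complex of a degeneration. In Section 3 we construct the ring and its map to Laurent polynomials. In Section 4 we identify the Floer potential with a theta function. Section 5 contains the main theorem, its corollaries and examples.

\section{Toric degenerations and anticanonical divisors}
\subsection{Degenerations and their potentials}
Let $M\approx\Z^n$, $n\ge2$, be a lattice and $N$ its dual. Let $X_\Delta$ be a normal toric Fano variety with fan in $M_\R$. Denote by $\Delta^*\subset M_\R$ the convex hull of the primitive generators of its rays, and by $\Delta\subset N_\R$ the polytope of functionals that are at least $-1$ on $\Delta^*$. The {\em mirror torus} is $\TT=\Spec\C[M]$. We write $x^\alpha$, $\alpha\in M$, for its characters and $\Omega_\TT$ for its invariant volume form. For singularities of pairs we follow \cite{KM,Ko}.

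\begin{defn}
A {\em toric degeneration} is a flat projective morphism $\xx\to T$ to a smooth affine curve with a point $0\in T$, such that $X_0=X_\Delta$, the other fibers $X_t$ are smooth, and $-K_\xx$ is $\Q$-Cartier and ample.
\end{defn}

We shrink $T$ whenever needed. In particular, we assume that $t:T\to\C$ is an \'etale function vanishing only at $0$.

The variety $\xx$ is klt by inversion of adjunction. Therefore the sheaves $\OO(-dK_\xx)$ are Cohen--Macaulay \cite[Corollary 5.25]{KM} and restrict to $\OO(-dK_{X_0})$. For $d\ge0$ they have no higher cohomology on the fibers. So
\[
V=\Spec\bigoplus_{d\ge0}H^0(\xx,-dK_\xx)
\]
is a flat family of anticanonical cones over $T$. Its central fiber $V_0$ is the affine toric variety of the cone $\sigma\subset M_\R\oplus\R$ spanned by $\Delta^*\times\{1\}$.

Embed $\xx$ by sections of a multiple of $-K_\xx$ which restrict to the monomials on $X_0$, and use the Fubini--Study form. Let $L\subset X_0$ be the fiber of the moment map over the origin. Symplectic parallel transport along the real $t$-axis takes it to monotone Lagrangian tori $L_t\subset X_t$, see \cite{GM}. We have $H_1(L_t)=M$.

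For a class $\beta\in H_2(X_t,L_t)$ of Maslov index 2, let $n_\beta\in\Z$ be the number of holomorphic disks through a general point of $L_t$, for a general compatible almost complex structure. The signs are defined by the translation invariant framing of $L_t$, and are normalized so that the standard toric disks are positive. The {\em Floer potential} is
\[
W=\sum n_\beta\,x^{\dd\beta}\in\C[M].
\]
Its constant term vanishes, cf. \cite{To}, so here and below we sum only over classes with $\dd\beta\ne0$. By \cite[Theorem 1]{GM}, the convex hull of the exponents with odd coefficients is $\Delta^*$. In particular, the origin is an interior point of the Newton polytope of $W$.

\begin{defn}\label{def-adm}
A divisor $\DD=\DD_1+\dots+\DD_k\in|-K_\xx|$, $1\le k<n$, is {\em admissible} if the following conditions hold.
\begin{enumerate}
\item Its restriction to $X_0$ is the toric boundary.
\item For general $t$ the pair $(X_t,D_t)$, $D_t=\DD|_{X_t}$, is dlt, and the divisors $D_{i,t}=\DD_i|_{X_t}$ and all their intersections are non-empty and irreducible.
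\end{enumerate}
\end{defn}

\begin{lem}\label{lem-adm}
If a general fiber has an anticanonical divisor with canonical singularities, then there is an admissible divisor with $k=1$.
\end{lem}
\begin{proof}
The spaces $H^0(X_t,-K_{X_t})$ form a vector bundle over the affine curve $T$. Choose a section which gives the toric boundary at $0$ and the given divisor at another point. At that point the pair is plt by inversion of adjunction, and so it is plt for general $t$. Then $D_t$ is normal. It is also ample, hence connected, and therefore irreducible.
\end{proof}

From now on we fix an admissible divisor $\DD=\{s=0\}$. We view $s$ also as a function of degree one on $V$. Let $\Omega_t$ be the volume form on $X_t\setminus D_t$ inverse to the section $s$. For small $t$ its phase on $L_t$ is almost constant, so the Maslov index of $\beta$ is $2\beta\cdot D_t$. Thus
\[
W=W_1+\dots+W_k,\qquad W_i=\sum(\beta\cdot D_{i,t})\,n_\beta\,x^{\dd\beta}.
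\]

\subsection{The dual complex}
The pair $(\xx,\DD+X_0)$ is log canonical by inversion of adjunction \cite{Kk}. Take a projective log resolution $\pi:\xx'\to\xx$, let $E=\sum E_i$ be the reduced inverse image of $\DD\cup X_0$, and write
\[
K_{\xx'}+E=\pi^*(K_\xx+\DD+X_0)+\sum a_iE_i,\qquad a_i\in\Z_{\ge0}.
\]
The form $\Omega_t\wedge dt/t$ has order $a_i-1$ along $E_i$. We require the following.
\begin{enumerate}
\item[(a)] The map $\pi$ is an isomorphism over the complement of $\DD\cup X_0$ and, for $t\neq0$, over the simple normal crossing locus of $(X_t,D_t)$.
\item[(b)] There is a very ample divisor $H=\sum h_iE_i$ with all $h_i>0$.
\item[(c)] Every non-empty intersection of components with $a_i=0$ is connected.
\end{enumerate}
Conditions (a) and (b) hold for a resolution by blow-ups which preserves the simple normal crossing locus \cite{BM}. Condition (c) is then achieved by blowing up strata in the central fiber.

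Let $E_0,E_1,\dots,E_k$ be the strict transforms of $X_0,\DD_1,\dots,\DD_k$. By the dlt condition, all other components with $a_i=0$ lie over $0\in T$. Let $\KK$ be the dual complex of the components with $a_i=0$. It is simplicial by (c). Denote by $\KK_\Z$ the set of non-negative integer vectors $\nu=(\nu_i)$ whose support is a simplex of $\KK$ or is empty, and by $e_i$ the basis vectors.

\begin{lem}\label{lem-complex}
Every simplex of $\KK$ lies in an $n$-simplex, and every $(n-1)$-simplex lies in at most two. Any two $n$-simplices containing a given (possibly empty) simplex are joined by a chain of $n$-simplices containing it, in which neighbors share a facet.
\end{lem}
\begin{proof}
The divisor $\sum a_iE_i$ is effective and exceptional. By \cite[Theorem 1.8]{Bi}, the minimal model program for $K_{\xx'}+E$ over $\xx$ contracts it and ends with a dlt pair $(\xx'',E'')$ with $K_{\xx''}+E''\sim0$. The program changes nothing outside of the components with $a_i>0$, and no log canonical place is centered in these components. So $\KK$ is the dual complex of $E''$.

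By adjunction, each stratum of $(\xx'',E'')$ is again a dlt pair with trivial log canonical class. It has a connected non-empty fiber over $0$, since it either lies over $0$ or has an irreducible general fiber. The strata dominating $T$ have dimension at least $n+1-k\ge2$. So a one-dimensional stratum is a complete curve, and by adjunction it contains at most two zero-dimensional strata. There is at least one zero-dimensional stratum, namely the center on $E_0$ of a toric valuation of rational rank $n$.

Now we use \cite[Theorem 4.40]{Ko}. For a projective morphism from a dlt pair with trivial log canonical class, it says that the minimal strata meeting a connected fiber have the same dimension, and that any two of them are joined by a chain in which neighbors lie in a stratum of dimension one more. Applying this to $\xx''$ and to each stratum proves the lemma.
\end{proof}

Let $\C[\KK]$ be the Stanley--Reisner ring of $\KK$. It has a monomial basis indexed by $\KK_\Z$. We grade it by giving the $i$th variable the degree $h_i$.

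\begin{lem}\label{lem-SR}
The canonical module $\omega_{\C[\KK]}$ vanishes in negative degrees. It is freely generated by any non-zero element of degree zero.
\end{lem}
\begin{proof}
By the formula of Hochster and Gr\"abe \cite{Gr}, this module is multigraded by $\KK_\Z$. Its component of multidegree $\nu$ consists of the $n$-chains formed by simplices containing $\operatorname{supp}\nu$ whose boundary vanishes on the facets containing $\operatorname{supp}\nu$. Monomials act by restriction of chains. By Lemma \ref{lem-complex}, each component has dimension at most one, and its non-zero elements have no zero coefficients.
\end{proof}

\section{Fusion of holomorphic membranes}
\subsection{Membranes and their types}
We consider disks in the total space $V$, on which $t$ need not be constant. To degenerate them to the toric fiber, put
\[
\VV=\{t=\eps\tau\}\subset V\times\C^2,\qquad f=s\tau.
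\]
For $\eps\ne0$ the fiber $\VV_\eps$ is a copy of $V$. The fiber $\VV_0=V_0\times\C$ is toric with boundary $\{f=0\}$. The open set $\VV^\circ=\{f\ne0\}$ is the product of $\xx\setminus\DD$ and the torus with coordinates $s,\tau$. On it $\eps$ is a submersion. The fibers have dimension $r=n+2$ and carry the volume form
\[
\Omega=\Omega_t\wedge\frac{ds}{s}\wedge\frac{d\tau}{\tau}.
\]

Let $B\subset\C$ be a closed round disk with coordinate $\zeta$. Denote by $\OO(B)$ the Banach algebra of holomorphic functions whose boundary values are of Sobolev class $H^1$.

\begin{defn}
A {\em membrane} is a map $\gamma:B\to\VV_\eps$, for some $\eps\in\C$, whose coordinates belong to $\OO(B)$ and such that $\gamma(\dd B)\subset\VV^\circ$.
\end{defn}

The space of membranes is a closed subspace of the space of $H^1$-loops in $\VV^\circ$. We attach a {\em type} to each zero $p$ of $f\circ\gamma$.

If $\eps=0$, then near $p$ we have
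\begin{equation}\label{eq-toric}
\gamma=(\zeta-p)^w\exp\phi
\end{equation}
with a holomorphic vector function $\phi$. The type is the lattice point $w\in\sigma\times\R_{\ge0}$. We call such types {\em toric} and put $a(w)=0$.

If $\eps\ne0$, then $\gamma$ projects to a disk in $\xx$, which lifts to a disk $\gamma'$ in $\xx'$. The type is $v=(\nu,j)$, where $\nu_i=\ord_p(\gamma')^*E_i$ and $j=\ord_p(s\circ\gamma)$. For a $\Q$-divisor $G=\sum b_iE_i$ write $\nu(G)=\sum b_i\nu_i$. Put
\[
\deg\nu=\nu(\pi^*X_0)=\ord_p(\tau\circ\gamma),\qquad a(v)=\sum a_i\nu_i.
\]
We call $v$ {\em essential} if $a(v)=0$, i.e. if $\nu\in\KK_\Z$. Since a multiple of $\DD$ has no base points, a disk $\gamma'$ and a function $s$ define a membrane exactly when
\begin{equation}\label{eq-j}
j\ge\nu(\pi^*\DD)
\end{equation}
at all points. In particular, there are finitely many types with given $j$ and $\deg\nu$.

Fix an integer $C$ such that $H\le C\pi^*(\DD+X_0)$ and such that the monomial generators of $\C[\VV_0]$ divide $f^C$. Write generators of the module of sections of $H$ as $g_l/(st)^C$, where $g_l$ are functions of degree $C$ on $V$. Then $\gamma'=[g_0\circ\gamma:g_1\circ\gamma:\dots]$ and
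\begin{equation}\label{eq-base}
\min_l\ord_p(g_l\circ\gamma)=C\ord_p(f\circ\gamma)-\nu(H).
\end{equation}
So $\gamma'$ depends continuously on $\gamma$ as long as the types stay fixed. Suppose that $B$ is small, and choose local coordinates $z_0,\dots,z_n$ on $\xx'$ adapted to $E$, renumbering the $\nu_i$ accordingly. Then the membranes with a single zero of type $v$ are locally parameterized by $\eps$, $p$ and $\phi\in\OO(B)^r$ as
\begin{equation}\label{eq-param}
z_i=\begin{cases}(\zeta-p)^{\nu_i}\exp\phi_i,&\nu_i>0,\\ \phi_i,&\text{otherwise},\end{cases}
\qquad s=(\zeta-p)^j\exp\phi_{n+1}.
\end{equation}

\subsection{Finite-dimensional models}
Embed $\VV$ into an affine space with coordinates $(\eps,y,y')\in\C\times\C^r\times\C^e$. Choose polynomials $F=(F_1,\dots,F_e)$ vanishing on $\VV$. Let $J=\dd F/\dd y'$, let $\delta=\det J$, and let $J^\sharp$ be the adjugate matrix.

Fix a membrane $\gamma_0$. For a general choice of $F$ and of the linear coordinates, $\delta\circ\gamma_0$ has no zeroes on $\dd B$. Indeed, at each point of $\VV^\circ$ the bad choices have real codimension at least two, while the loop is rectifiable.

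For a membrane $\gamma$ near $\gamma_0$, let $q$ and $q'$ be the monic polynomials in $\zeta$ with the same zeroes in $B$ as $f\circ\gamma$ and $\delta\circ\gamma$. Put
\[
P=q^{2C+1}q',\qquad \lambda(\gamma)=(\eps,\ q,\ q',\ y\bmod Pq',\ y'\bmod P).
\]
This point belongs to the finite-dimensional algebraic set $\Lambda$ given by
\[
q\mid f,\qquad q'\mid\delta,\qquad P\mid F,\qquad Pq'\mid J^\sharp F.
\]
The last condition is well defined in the presence of the others. Adding $P\xi'$ to $y'$ changes $J^\sharp F$ by $P\delta\xi'$ and by multiples of $PF$ and $P^2$, and all these are divisible by $Pq'$. The next lemma is an analytic version of the argument in \cite{Dr}.

\begin{lem}\label{lem-chart}
A neighborhood of $\gamma_0$ in the space of membranes is biholomorphic to the product of a neighborhood of $\lambda(\gamma_0)$ in $\Lambda$ and a ball in $\OO(B)^r$, with $\lambda$ as the first projection. Moving by $\xi$ in the ball adds $Pq'\xi$ to $y$.
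\end{lem}
\begin{proof}
Let $y_0,y_0'$ be the coordinates of $\gamma_0$. The nearby maps with given residues are
\[
y=y_0+\tilde y+Pq'\xi,\qquad y'=y_0'+\tilde y'+P\xi'.
\]
Here $\tilde y,\tilde y'$ are small polynomial remainders determined by the residues, and $\xi,\xi'$ are small. Let $\Psi$ be the Weierstrass quotient of $J^\sharp F$ by $Pq'$. It is holomorphic in all the variables. At $\gamma_0$ its derivative in $\xi'$ is multiplication by the unit $(\delta\circ\gamma_0)/q'$. So the equation $\Psi=0$ determines $\xi'$ as a holomorphic function of the other variables.

Over $\Lambda$ the Weierstrass remainder vanishes, so $\Psi=0$ is equivalent to $J^\sharp F=0$, and thus to $F=0$. Near $\gamma_0(\dd B)$ the set $\{F=0\}$ is smooth of dimension $r+1$, so it coincides there with $\VV$. By the identity theorem all the solutions lie in $\VV$.
\end{proof}

We call such a neighborhood in $\Lambda$ a {\em chart}. Charts {\em factorize} in the following sense. Surround the distinct zeroes of $(f\delta)\circ\gamma_0$ by small disjoint disks. By the Chinese remainder theorem, the germ of $\Lambda$ is the fiber product, over the $\eps$-line, of the germs defined by the restrictions of $\gamma_0$ to these disks.

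The types of $\gamma$ depend only on $\lambda(\gamma)$, and they do so constructibly. Indeed, $\lambda(\gamma)$ determines $\gamma$ modulo $q^{2C+1}$. For $\eps=0$ this determines the orders of the monomial generators. For $\eps\neq0$ it determines $\gamma'$ modulo $q^{C+1}$ by \eqref{eq-base}, while $\nu_i\le\nu(H)\le C\ord_pq$.

For non-zero types $v_1,\dots,v_m$, let $Z(v_1,\dots,v_m)\subset\Lambda\times\C^m$ be the set of points $(\lambda,p_1,\dots,p_m)$ such that the $p_i$ are distinct, are all the roots of $q$, and have types $v_i$. The same notation is used for toric types, in which case $\eps=0$.

\begin{lem}\label{lem-dim}
Each chart has an integer $I$ with the following property. The set $Z(v_1,\dots,v_m)$ is a manifold. Its projection to the coordinates $(\eps,p_1,\dots,p_m)$, or to $(p_1,\dots,p_m)$ for toric types, is a submersion with fibers of dimension $I-\sum a(v_i)$. If $q=1$, then the chart is a manifold on which $\eps$ is a submersion.
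\end{lem}
\begin{proof}
Let $\varpi$ be the winding number of $dy_1\wedge\dots\wedge dy_r/\Omega$ along $\gamma(\dd B)$, and put $I=r\deg(Pq')-\varpi$. This number is locally constant. It is additive under factorization, since the ratio of the two forms is invertible where $f\delta\ne0$. So we may assume that $B$ is small and $m\le1$.

Use the parameters \eqref{eq-param} or \eqref{eq-toric}, and fix $\eps$ and $p$. The differential of $\phi\mapsto y$ is an $r\times r$ matrix $Q$ over $\OO(B)$. In terms of $\phi$ the form $\Omega$ vanishes to order $a(v)$ at $p$ and has no other zeroes or poles. So $\det Q$ has $\varpi+a(v)$ zeroes, and this is the codimension of $Q\,\OO(B)^r$ in $\OO(B)^r$. The fibers of $\lambda$ consist of membranes of the same type. Hence, by Lemma \ref{lem-chart}, $Q$ maps the kernel of $d\lambda$ onto $Pq'\OO(B)^r$. Thus $d\lambda$ has constant rank $I-a(v)$.

By Lemma \ref{lem-chart} the map from membranes of type $v$ onto $Z(v)$ is open, so the constant rank theorem gives the assertion. For $q=1$ the same argument applies with local coordinates on the fibers of $\VV^\circ$, including the fiber $\eps=0$.
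\end{proof}

\subsection{Specialization of cycles}
From now on the letter $v$ denotes essential types and the letter $w$ denotes toric types. Let $[v_1,\dots,v_m]$ and $[w_1,\dots,w_m]$ be the cycles defined by the closures of the corresponding sets in $\Lambda\times\C^m$.

\begin{prop}\label{prop-spec}
There are non-negative integers $c(v_1,v_2;v)$ and $\mu(v;w)$, depending only on the types, such that in every chart
\begin{align}
\dv(p_1-p_2)\cdot[v_1,\dots,v_m]&=\sum_vc(v_1,v_2;v)\,[v,v_3,\dots,v_m],\label{eq-fuse}\\
\dv(\eps)\cdot[v_1,\dots,v_m]&=\sum_{w_1,\dots,w_m}\prod_i\mu(v_i;w_i)\,[w_1,\dots,w_m],\label{eq-degen}\\
\dv(p_1-p_2)\cdot[w_1,w_2]&=[w_1+w_2].\label{eq-torfuse}
\end{align}
\end{prop}
\begin{proof}
Let $h$ be $p_1-p_2$ or $\eps$. The cycle $[v_1,\dots,v_m]$ has dimension $I+m+1$, so the divisor of $h$ on it has dimension $I+m$. This divisor is covered by finitely many sets from Lemma \ref{lem-dim}. By that lemma, each further collision of points, each non-essential type, and (for $h=p_1-p_2$) the additional condition $\eps=0$ lower the dimension. So only components of the cycles on the right-hand sides of \eqref{eq-fuse} and \eqref{eq-degen} occur. It remains to study the coefficients.

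The coefficient of a component is the number of connected components of the Milnor fiber of $h$ at its general point, as one sees on the normalization. At any point this number is the dimension of the stalk of nearby cycles in degree zero. So it depends only on the germ of the topological space with the function $h$, and it does not change under multiplication by a ball, even an infinite-dimensional one. By Lemma \ref{lem-chart} it can be computed in the space of membranes, and is independent of the chart.

Consider first \eqref{eq-fuse} with $m=2$, or \eqref{eq-degen} with $m=1$. The sets $Z(v)$ and $Z(w)$ are manifolds. So the coefficients define a locally constant function on the space of all membranes with a single zero of type $v$, respectively $w$. This function does not change when $B$ is replaced by a smaller disk around the zero. Indeed, by factorization and the last assertion of Lemma \ref{lem-dim}, this only removes a smooth factor. Any two germs of the same essential or toric type are joined by a path of such germs, by (c), \eqref{eq-toric} and \eqref{eq-param}. So the function is constant. This defines $c$ and $\mu$.

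For larger $m$, apply factorization at a general point of a component. In \eqref{eq-degen} the Milnor fiber is the product of the Milnor fibers of the factors. In \eqref{eq-fuse} the points $p_3,\dots,p_m$ contribute smooth factors. Their types do not change, because the boundary of $Z(v_i)$ has smaller dimension than any $Z(v)$.

Finally, the closure of the space of membranes with toric types $w_1,w_2$ is parameterized homeomorphically by $(\zeta-p_1)^{w_1}(\zeta-p_2)^{w_2}\exp\phi$. So the Milnor fiber is connected, which proves \eqref{eq-torfuse}.
\end{proof}

\subsection{The ring of theta functions}
Let $A$ be the vector space with a basis $\theta_v$ indexed by the essential types, including the zero type. Define a product by $\theta_0=1$ and
\[
\theta_{v_1}\theta_{v_2}=\sum_vc(v_1,v_2;v)\,\theta_v.
\]
The numbers $j$ and $\deg\nu$ count the zeroes of $s$ and $\tau$. So they are additive, and the sum is finite. The product is clearly commutative.

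Proper intersections with two Cartier divisors commute \cite[Theorem 2.4]{Fu}. Intersecting $[v_1,v_2,v_3]$ with $\dv(p_1-p_2)$ and $\dv(p_2-p_3)$ in the two orders shows that $A$ is associative. Intersecting $[v_1,v_2]$ with $\dv(p_1-p_2)$ and $\dv(\eps)$ in the two orders shows that $\theta_v\mapsto\sum_w\mu(v;w)\,w$ is a homomorphism from $A$ to the semigroup algebra of the toric types.

One generator is redundant. Let $o=(0,1)$ be the type with $\nu=0$ and $j=1$. Multiplying a membrane by $\zeta-p$, with respect to the $\C^\times$-action on the cone $V$, adds a zero of type $o$ at $p$, and every such zero is obtained in this way. This identifies the closure of the space of membranes with types $o,v$ with the product of $\operatorname{Int}B$ and the closure for the type $v$. Hence $\theta_o\theta_{(\nu,j)}=\theta_{(\nu,j+1)}$. In the same way the image of $\theta_o$ is the toric type $(0,1,0)\in M\oplus\Z\oplus\Z$. Therefore
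\[
R=A/(\theta_o-1)
\]
has a basis $\theta_\nu$, $\nu\in\KK_\Z$, and is graded by $\deg\nu$. We get a graded homomorphism $\psi:R\to\C[M][u]$ given by
\[
\psi(\theta_\nu)=u^{\deg\nu}\vartheta_\nu,\qquad
\vartheta_\nu=\sum_{\alpha\in M}\mu\big((\nu,j);(\alpha,j,\deg\nu)\big)\,x^\alpha,
\]
where $j$ is any integer satisfying \eqref{eq-j}.

\begin{prop}\label{prop-gr}
The subspaces $R_{\le h}$ spanned by the $\theta_\nu$ with $\nu(H)\le h$ form a multiplicative filtration, and the associated graded ring is $\C[\KK]$. In particular, $R$ is finitely generated, and its part of degree zero is the polynomial ring $R_0=\C[\theta_{e_1},\dots,\theta_{e_k}]$.
\end{prop}
\begin{proof}
Let membranes with two zeroes of types $(\nu',j')$ and $(\nu'',j'')$ converge to a membrane with one zero of type $(\nu,j'+j'')$. Common zeroes of the functions $g_l\circ\gamma$ persist in the limit. So \eqref{eq-base} gives $\nu(H)\le\nu'(H)+\nu''(H)$. In the case of equality there are no new common zeroes. Then the lifts to $\xx'$ converge uniformly, and $\nu=\nu'+\nu''$.

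Conversely, suppose that $\nu=\nu'+\nu''\in\KK_\Z$. Near a small membrane of this type the lifts stay in one coordinate neighborhood, by what was just said. So the closure is parameterized homeomorphically by \eqref{eq-param}, with $(\zeta-p)^{\nu_i}$ replaced by $(\zeta-p_1)^{\nu'_i}(\zeta-p_2)^{\nu''_i}$ and similarly for $s$. The Milnor fiber is connected, so the coefficient is one.

The vectors $\nu$ of degree zero are those supported on the simplex $\{1,\dots,k\}$, which gives the last assertion.
\end{proof}

The next proposition uses the fact that the central fiber is a single toric variety.

\begin{prop}\label{prop-mono}
The image of $\psi$ contains $u$, and for every $\alpha\in M$ it contains $u^dx^\alpha$ for some $d$.
\end{prop}
\begin{proof}
Lift a general translate of the germ $\zeta\mapsto\zeta^\alpha$ from $X_0$ to $E_0$. Let $\nu_i$, $i\ne0$, be its orders of contact with $E_i$. They are the values on $E_i|_{E_0}$ of the toric valuation $\alpha$. The log discrepancy of this valuation for the toric pair is zero, and it is at least $\sum a_i\nu_i$. So for any $\nu_0>0$ we get a vector $\nu\in\KK_\Z$. Fix $j\ge\nu(\pi^*\DD)$, a condition independent of $\nu_0$.

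Let $z_0$ be the local coordinate defining $E_0$. Put $z_0=\eps\zeta^{\nu_0}$, keep the other coordinates of our germ, and put $s=\zeta^j$. These membranes have type $(\nu,j)$, and as $\eps\to0$ they converge to a membrane of toric type $(\alpha,j,\deg\nu)$. The winding number of the boundary allows no other toric type near this limit. So $x^\alpha$ occurs in $\vartheta_\nu$ with a positive coefficient.

We claim that no other monomial occurs if $\nu_0$ is large. Lift each monomial generator of $\C[V_0]$ to a homogeneous function $g$ on $V$, say of degree $d$. The poles of $g/s^d$ on $\xx'$ are bounded by $d\pi^*\DD$. Its restriction to $E_0$ is a character, and hence is locally a unit times a monomial in the $z_i$. The difference between $g/s^d$ and this restriction is divisible by $z_0$. So for large $\nu_0$ the order of $g$ on every germ of type $(\nu,j)$ is the value of the generator on $(\alpha,j)$. Orders can only grow in the limit. Thus, if $x^{\alpha'}$ occurs in $\vartheta_\nu$, then $(\alpha'-\alpha,0)\in\sigma$, and so $\alpha'=\alpha$.

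For $\alpha=0$ we may take $\nu=e_0$ and $j=0$, since $(\alpha',0)\in\sigma$ already implies $\alpha'=0$. This gives $u$.
\end{proof}

\section{Membranes of Maslov index 2}
We now compare the multiplicities $\mu$ with the count of disks bounded by $L_t$.

\begin{prop}\label{prop-floer}
We have $\vartheta_{e_i}=W_i$ for $i=1,\dots,k$.
\end{prop}
\begin{proof}
The tori $L_t$ with small real $t$ sweep a real analytic totally real submanifold of $\xx$ of dimension $n+1$. Identify $L$ with the unit torus, transport its characters along this submanifold and extend them holomorphically. We get a map $\chi$ from a neighborhood of $L$ in $\xx$ to $M\otimes\C^\times$. Together with $t$ it is a coordinate system, and in this system each $L_t$ is the unit torus.

Let $B$ be the unit disk and $v=(e_i,1)$. For $\alpha\in\Delta^*\cap M$ let $\gamma_\alpha$ be the toric membrane $\zeta\mapsto\zeta^{(\alpha,1,0)}$, and fix its small neighborhood $U_\alpha$. For $\gamma\in U_\alpha$ we may write on a fixed collar of $\dd B$
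\[
(\chi,s,\tau)\circ\gamma=\zeta^{(\alpha,1,0)}\exp\phi,\qquad\phi=\phi_-+\phi_+,
\]
where $\phi_-$ consists of the negative powers of $\zeta$. Put $\Phi_0(\gamma)=\phi_+\in\OO(B)^r$. Let $\Phi_1(\gamma)\in\OO(B)^r$ be the function with the same real part on $\dd B$ as $\phi$ and the same value at $1$. Denote by $\mathcal Z_\alpha\subset U_\alpha$ the complex Banach manifold of membranes with $\eps=t$ and with a zero of type $v$ at the origin. We consider the equations
\begin{equation}\label{eq-homotopy}
(1-b)\Phi_0(\gamma)+b\,\Phi_1(\gamma)=(\sqrt{-1}\,\varsigma,0,0),\qquad\gamma\in\mathcal Z_\alpha,
\end{equation}
where $0\le b\le1$, and $t>0$ and $\varsigma\in M_\R$ are small.

{\em The case $b=1$.} A holomorphic disk of Maslov index 2 in $(X_t,L_t)$ meets $D_t$ once and transversally. Suppose that it meets $D_{i,t}$ and passes through the point $\chi=\exp(\sqrt{-1}\,\varsigma)$. Place these two points at $0$ and $1$, and lift the disk to $\VV$ by $s=\zeta$, $\tau=1$. Inside $U_\alpha$ these lifts are exactly the solutions of \eqref{eq-homotopy} with $b=1$.

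We claim that for small $t$ and $\varsigma$ each lift lies in some $U_\alpha$. Let $g$ be a lift to $V$ of a monomial generator of $\C[V_0]$. There is a lift $g'$ of another monomial with $gg'\equiv s^d\bmod t$. On $\dd B$ both functions have modulus $1+o(1)$ as $t\to0$. By the maximum principle,
\[
|\zeta|^d-o(1)\le|g\circ\gamma|\le1+o(1).
\]
So the disks are bounded, and they map a fixed collar into the domain of $\chi$. By Schwarz reflection and Montel's theorem, any sequence of them with $t,\varsigma\to0$ has a subsequence converging up to the boundary. The limit is a toric membrane with a single zero at the origin and with boundary on the unit torus. So it is one of the $\gamma_\alpha$.

{\em The case $b=0$.} The map $\Phi_0$ is a coordinate system on the toric membranes near $\gamma_\alpha$ with $p=0$. So it immerses the fiber of $\lambda$ through $\gamma_\alpha$ with codimension $I$. By the implicit function theorem, \eqref{eq-homotopy} reduces to $I$ holomorphic equations on the chart. These cut $Z((\alpha,1,0))\cap\{p=0\}$ transversally at one point. The cycles are invariant under translations of $p$. So $\Phi_0|_{\mathcal Z_\alpha}$ is Fredholm of index zero, and by \eqref{eq-degen} the number of solutions, counted with multiplicities, is $\mu(v;(\alpha,1,0))$.

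For $\alpha=0$ this number vanishes. Indeed, let $\varsigma=0$. The circle action $\gamma(\zeta)\mapsto\rho^{-1}\gamma(\rho\zeta)$, $|\rho|=1$, preserves the finite set of solutions, and so fixes each of them. A fixed membrane projects to a point of $\xx$, so it does not have type $v$. Thus $\vartheta_{e_i}$ has no constant term. From now on $\alpha\ne0$.

{\em The homotopy.} The function $\phi_-$ is holomorphic and uniformly bounded outside of a circle of radius less than one. So it ranges over a precompact set, and its differential is a compact operator. The difference $\Phi_1-\Phi_0$ is a bounded real linear function of $\phi_-$. Hence \eqref{eq-homotopy} is a homotopy of Fredholm equations of index zero. It expresses $\phi_+$ through $\phi_-$, so its solutions form a precompact set.

As $t,\varsigma\to0$ the solutions tend to $\gamma_\alpha$, because $\phi_-=0$ for toric membranes with $p=0$. So they stay away from the boundary of $U_\alpha$. For fixed $t$, a limit of solutions has $s=\zeta$ and $\tau=1$. It has type $v$ unless it passes through the vertex of the cone over $X_t$. In that case it has type $o$, i.e. $\zeta^{-1}\gamma$ is a membrane. This is a closed condition which fails for $\gamma_\alpha$, so it fails on $U_\alpha$. Thus the set of solutions is compact. Orient the determinant lines by continuity from the complex orientation at $b=0$. Then the degree at $b=1$ is $\mu(v;(\alpha,1,0))$.

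{\em Regularity and signs.} At a solution with $b=1$, let $\mathcal T$ be the pullback of $T_{X_t}(-\log D_t)$. The pair $(\mathcal T,TL_t)$ has Maslov index zero. It differs from the usual Riemann--Hilbert problem of the disk by a complex line, which accounts for the position of the origin. As $\varsigma$ varies, the solutions form a finite-dimensional real analytic set. By Sard's theorem for its strata, if $\varsigma$ is general then each solution has $n$ holomorphic sections of $(\mathcal T,TL_t)$ which are independent at $1$. Their exterior product is a non-zero section of a line bundle of Maslov index zero, so it has no zeroes. Thus the pair is trivial and all our disks are regular. No bubbling is possible, by monotonicity and since $\alpha\ne0$. So these disks compute the coefficient of $x^\alpha$ in $W_i$.

It remains to compare the signs. Extend the invariant frame of $\mathcal T$ from the collar to a smooth frame over $B$. The Cauchy--Riemann operator becomes $\bar\dd+\mathcal A$, where $\mathcal A$ is supported in the interior. Consider the square of Fredholm operators
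\[
\dot\phi\mapsto\big((\bar\dd+b'\mathcal A)\dot\phi,\ (1-b)\Phi_0(\dot\phi)+b\,\Phi_1(\dot\phi)\big),\qquad0\le b,b'\le1.
\]
They are invertible for $b'=0$ and complex linear for $b=0$. The sign given by the invariant framing is obtained by transporting the orientation along the side $b=1$. The sign in our degree is obtained by transporting it along the side $b'=1$. Since the square is contractible, the two signs agree.
\end{proof}

\section{Calabi--Yau compactification of the Floer potential}
We use the following standard fact. The invariant volume form of an algebraic torus has at most a simple pole along any divisor on any birational model, and it has a pole only if the valuation of this divisor is toric. Since the origin is interior to the Newton polytope of $W$,
\begin{equation}\label{eq-pole}
\text{every non-trivial toric valuation of $\TT$ is negative on $W$.}
\end{equation}

\begin{thm}\label{thm-main}
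Let $\xx\to T$ be a toric degeneration with an admissible divisor $\DD_1+\dots+\DD_k$. Then $Y=\Proj R$ is a normal variety with canonical singularities. It contains $\TT$ as an open subset, and $\Omega_\TT$ has neither zeroes nor poles on $Y$. The map
\[
(W_1,\dots,W_k):\TT\to\C^k
\]
extends to a surjective projective morphism $Y\to\C^k$ with connected fibers. In particular, a general level set $\{W_1=c_1,\dots,W_k=c_k\}$ is a dense open subset of a Calabi--Yau variety of dimension $n-k$.
\end{thm}
\begin{proof}
Consider the Rees algebra $S=\bigoplus_hR_{\le h}\hbar^h$, graded by the powers of $\hbar$. By Proposition \ref{prop-gr} we have $S/\hbar S=\C[\KK]$. So $S$ is reduced, finitely generated and of dimension $n+2$. Extend $\psi$ to a homomorphism $S\to\C[M][u,\hbar]$, and let $S'$ be the normalization of $\psi(S)$. By Proposition \ref{prop-mono}, $\Spec S'$ is birational to the torus $\TT\times(\C^\times)^2$. So it is the normalization of a component of $\Spec S$ of maximal dimension. Duality gives an inclusion of graded canonical modules $\omega_{S'}\subset\omega_S$, where $\omega_{S'}$ consists of the rational top forms without poles on $\Spec S'$.

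We claim that the form
\[
\eta=\Omega_\TT\wedge\frac{du}u\wedge d\hbar,
\]
which has degree one, belongs to $\omega_{S'}$. Suppose that it has a pole along a prime divisor $\Gamma\subset\Spec S'$. Then $\ord_\Gamma$ is toric and $\ord_\Gamma\hbar=0$. So $\ord_\Gamma$ is non-negative on $\psi(R)$. This ring contains $u$, and it contains $W$ by Proposition \ref{prop-floer}. By \eqref{eq-pole}, $\ord_\Gamma$ is the order of vanishing in $u$. Then all elements of $\psi(S)$ of positive degree in $u$ vanish on $\Gamma$. So $\Gamma$ is finite over the spectrum of the Rees algebra of $R_0$, which has dimension $k+1\le n$. But $\dim\Gamma=n+1$. This contradiction proves the claim.

Dualizing $0\to S(-1)\to S\to\C[\KK]\to0$, we get an injection
\[
\omega_S/\hbar\,\omega_S\hookrightarrow\omega_{\C[\KK]}
\]
which lowers degrees by one. By Lemma \ref{lem-SR}, $\omega_S$ vanishes in degrees below one. So $\eta\notin\hbar\,\omega_S$, and by the same lemma the image of $\eta$ freely generates $\omega_{\C[\KK]}$. The graded Nakayama lemma gives $\omega_S=S\eta$.

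An element of $\ker\psi\subset S$ annihilates $\eta$, so it is divisible by $\hbar$. The quotient again lies in $\ker\psi$, so $\ker\psi=0$. Now the inclusions
\[
S\eta\subset S'\eta\subset\omega_{S'}\subset\omega_S=S\eta
\]
show that $S=S'$ and that $\eta$ has no zeroes. Inverting $\hbar$, we see that $R$ is a normal domain and that $\Omega_\TT\wedge du/u$ has neither zeroes nor poles on $\Spec R$.

Thus $Y$ is a normal variety, projective over $\Spec R_0=\C^k$. By Proposition \ref{prop-mono} its open subset $\{u\ne0\}$ is $\TT$. By Proposition \ref{prop-floer} the projection restricts there to $(W_1,\dots,W_k)$. A regular function on $Y$ is integral over $R_0$, so it belongs to $R_0$ by normality of $R$. Hence the fibers are non-empty and connected.

Suppose that $\Omega_\TT$ has order $a-1$ along a prime divisor of $Y$. The cone over this divisor is a prime divisor of $\Spec R$. Its valuation is monomial in $u$ and in a local equation of the original divisor, and takes a positive integer value $e$ on that equation. So the order of $\Omega_\TT\wedge du/u$ along the cone is $ea-1$. This order is zero, whence $a=1$. Thus $\Omega_\TT$ trivializes $K_Y$.

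The function $W$ is regular on $Y$. By \eqref{eq-pole}, no divisor on a resolution of $Y$ is toric. So $\Omega_\TT$ has no poles on the resolution, which means that $Y$ has canonical singularities. A general fiber then has canonical singularities by Bertini's theorem, and trivial canonical class by adjunction.
\end{proof}

For $k=1$ we obtain the statement announced in the introduction, and we can add a fiber at infinity.

\begin{corollary}\label{coro-LG}
Suppose that a general fiber $X$ of a toric degeneration has an anticanonical divisor with canonical singularities. Then the Floer potential $W$ is a toric Landau--Ginzburg model of $X$, with terminal singularities allowed in the compactification.

If moreover $h^0(X,-K_X)\ge2$, then $W$ extends to a morphism $W:\bar Y\to\Pp^1$ from a projective variety $\bar Y\supset\TT$ with $\Q$-factorial terminal singularities, whose fiber at infinity is reduced and anticanonical. In this case a general fiber $Y_c$ has $H^i(Y_c,\OO)=0$ for $0<i<n-1$.
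\end{corollary}
\begin{proof}
The Newton polytope of $W$ contains $\Delta^*$ by \cite{GM}, and is contained in it by Proposition \ref{prop-floer}. By \cite[Theorem 1.1]{To}, for any monotone torus and $d\ge2$ the constant term of $W^d$ is the $d$th coefficient of the regularized quantum period. The compactification is a crepant terminal model of the variety $Y$ given by Lemma \ref{lem-adm} and Theorem \ref{thm-main}.

Suppose that $h^0(X,-K_X)=\#(\Delta\cap N)\ge2$. A non-zero lattice point of $\Delta$ defines a toric divisor along which $W$ has a simple pole. Take a smooth projective compactification of $\TT$ which contains this divisor and on which $W$ is a morphism to $\Pp^1$. The divisor $G=\dv\Omega_\TT+W^*(\infty)$ is effective by \eqref{eq-pole}. It is disjoint from $\TT$ and does not contain the chosen toric divisor. Each finite fiber meets $\TT$, so $G$ contains no whole fiber.

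A general fiber has a good minimal model by Theorem \ref{thm-main}. Therefore the minimal model program with scaling over $\Pp^1$ terminates \cite[Theorem 2.12 and Corollary 2.9]{HX}. Let $\bar Y$ be its result. The program changes nothing outside of $G$. On $\bar Y$ the transform of $G$ is relatively nef and contains no whole fiber. It is vertical, since a general fiber is a minimal model of a Calabi--Yau variety. By Zariski's lemma it is zero. So $W^*(\infty)$ is the polar divisor of $\Omega_\TT$, which is reduced and anticanonical.

Finally, $\bar Y$ is rational and has rational singularities. So the vanishing follows from Serre duality and the sequence $0\to\OO(K_{\bar Y})\to\OO_{\bar Y}\to\OO_{Y_c}\to0$.
\end{proof}

The central fiber enters the definition of $\psi$, but the ring $R$ does not depend on it.

\begin{corollary}\label{coro-charts}
Suppose that two toric degenerations with admissible divisors are isomorphic over $T\setminus\{0\}$, together with the divisors $\DD_i$. Then their mirror tori are open subsets of the same variety $Y\to\C^k$. In particular, their Floer potentials differ by a birational change of variables which preserves $\Omega_\TT$ up to a constant.
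\end{corollary}
\begin{proof}
After further blow-ups in the central fiber, one resolution $\xx'$ with properties (a)--(c) serves both degenerations. For $\eps\ne0$, the boundary of a membrane is in both cases a loop in $(\xx'\setminus E)\times\C^\times$. For large $j$ the condition \eqref{eq-j} holds for both degenerations, so membranes of given types form the same space of loops. The numbers $c(v_1,v_2;v)$ are determined by the closure of this space among all loops. Hence the two rings $R$ coincide, with their bases.

The ratio of the two volume forms is an invertible function on $Y$. So it is a unit of the polynomial ring $R_0$, i.e. a constant.
\end{proof}

\begin{exa}
For the degeneration of $\Pp^2$ to $\Pp(1,1,4)$, the polynomials with Newton polygon $\Delta^*$, unit coefficients at the vertices and no constant term are
\[
y+\frac{b}{y}+\frac{x+c+x^{-1}}{y^2}.
\]
Their general level curves have genus two, except when $b=0$ and $c=\pm2$. The multiplicities $\mu$ are non-negative, so Theorem \ref{thm-main} singles out the familiar potential $y+(1+x)^2/xy^2$ of the Chekanov torus. For $\Pp(a^2,b^2,c^2)$ the genus for a general polynomial is $1+\binom a2+\binom b2+\binom c2$, while the genus for the Floer potential is always one.
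\end{exa}

\begin{exa}
Let $X$ be a smooth spherical Fano variety, for instance a flag variety. Alexeev and Brion \cite{AB} degenerate $X$, polarized by a multiple of $-K_X$, to normal toric varieties. These families are $\Q$-Gorenstein, since the polarization agrees with a multiple of $-K_\xx$ outside of the irreducible central fiber. The system $|-K_X|$ has no base points. So both parts of Corollary \ref{coro-LG} apply to each of these degenerations, whether or not its polytope is reflexive.
\end{exa}

\begin{exa}
Let $X$ be a Fano manifold with an anticanonical divisor $\{s_1=0\}$ that has canonical singularities. Consider two toric degenerations of $X$ over $\C$ which are trivialized over $\C^\times$. Suppose that the same divisor $\{s_0=0\}\subset X$ tends to the toric boundary in both. For large $d$ the divisor $\{s_0+t^ds_1=0\}$ is admissible in both. So the two potentials are birationally equivalent by Corollary \ref{coro-charts}. No sequence of mutations between the degenerations is needed.
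\end{exa}

\begin{rmk}
The converse direction of the correspondence proposed in \cite{Pr1}, from Laurent polynomials to degenerations, is not addressed here. We also do not know whether a Fano manifold with a toric degeneration always has an anticanonical divisor with canonical singularities. If it does, then the first part of Corollary \ref{coro-LG} holds for every toric degeneration.
\end{rmk}

\end{document}
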